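\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\pt}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
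\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hard-wall universality for tensor products]{Hard-wall universality for tensor products of symplectic and orthogonal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take two irreducible representations of a symplectic or orthogonal group of rank $n$, with highest weights of order $n$, and choose an irreducible component of their tensor product with probability proportional to its dimension. We prove that, as $n\to\infty$, the shortest rows of its Young diagram converge to the determinantal process with the discrete hard-wall sine kernel. We assume only that the two factors have nontrivial limit shapes, that the limiting density of the product at the wall lies strictly between $0$ and $1$, and that the two shapes are not both rectangles of full height. The last condition cannot be dropped.

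This limit was known for determinantal models, such as the one given by skew $(\Sp_{2n},\Sp_{2k})$ Howe duality. Our proof uses no formula for the multiplicities. It rests on an eigenstate thermalization estimate for matrices with entries in the enveloping algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite-dimensional representation $W=\bigoplus_\nu c_\nu V_\nu$ of a compact Lie group defines a probability measure on highest weights,
\begin{equation}\label{eq:measure}
\PP_W(\nu)=\frac{c_\nu\dim V_\nu}{\dim W}.
\end{equation}
For a classical group of rank $n$, the coordinates of $\nu+\rho$ form a random configuration of $n$ particles on a lattice. For the symplectic and orthogonal groups the particles live on a half-line, and the origin acts on them as a wall. The behavior at the wall has no counterpart for the unitary groups.

This paper determines that behavior when $W$ is a tensor product of two large irreducible representations, so that the $c_\nu$ are the Littlewood--Richardson coefficients of type $B$, $C$ or $D$. In informal terms, Theorem~\ref{thm:main} says that \emph{if the limit shape of a tensor product is neither empty nor saturated at the wall, then the particles near the wall converge to the discrete hard-wall sine process, unless both factors are asymptotically rectangles of full height}. Nothing is assumed about the fine structure of the two highest weights, and their limit shapes need not be smooth. For two rectangles the conclusion can fail; see Proposition~\ref{prop:exception}.

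Our starting point is the work of Nazarov, Nikitin and Selemenchuk~\cite{NNS} on $W=(\bigwedge\CC^{2n})^{\otimes k}$ for $\Sp_{2n}$. By skew Howe duality the multiplicities are then dimensions of representations of $\Sp_{2k}$, and \eqref{eq:measure} is a Christoffel transform of the Krawtchouk ensemble. They identify four local regimes. At the wall they find the kernel
\[
\frac{\sin\phi(x-y)}{\pi(x-y)}-\frac{\sin\phi(x+y)}{\pi(x+y)},\qquad x,y\in\ZZ_{>0}.
\]
Kernels of this kind were obtained earlier by Borodin and Kuan~\cite{BK} for the Plancherel measures of $O(\infty)$; see~\cite{Cer} for $\Sp(\infty)$. All these models are determinantal at finite $n$, and the proofs go through the asymptotics of an explicit kernel.

No such structure is known for a general tensor product. On the global scale, the link with free probability goes back to Biane~\cite{Bia}. For weights of order $n$, Bufetov and Gorin~\cite{BG} proved the law of large numbers for all classical series, and Collins, Novak and \'Sniady~\cite{CNS} proved the underlying asymptotic freeness for the unitary groups. On the local scale, Ahn~\cite{Ahn} obtained the Airy process at the edge for certain tensor products of representations of $U(n)$. We know of no earlier result at the wall beyond the exactly solvable models. For sums of invariant random matrices, local universality is due to Che and Landon~\cite{CL} in the bulk and to Che and Lopatto~\cite{CLo} for the least singular value. Those proofs use Dyson Brownian motion, which is not available here.

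Our proof has three steps. Let $V$ be the defining representation, and let $A_1$, $A_2$ and $X$ be the Perelomov--Popov matrices~\cite{PP} of the two factors and of $W$. They act on $V\otimes W$, and the eigenspaces of $X$ correspond to the jumps of one particle by one site.

First, we show that $A_1$ and $A_1^2$ are almost scalar after compression to the eigenspaces near the wall. We use Schwinger--Dyson equations and approximate subordination, as Pastur and Vasilchuk~\cite{PV} and Kargin~\cite{Kar} did for random matrices. We then pass from a two-resolvent bound to eigenstate thermalization, following the idea of Cipolloni, Erd\H os and Schr\"oder~\cite{CES}. Two things are particular to our setting. The matrix entries do not commute, so partial transposes must be controlled. On the other hand, the reflection symmetry gives a deterministic bound on the resolvent at the wall, down to the lattice scale.

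Second, we read the off-diagonal blocks of $A_1$ as the rates of a reversible dynamics on highest weights. The first step identifies these rates near the wall. As a consequence, $\PP_W(\nu)$ is locally proportional to $(\dim V_\nu)^2$ in the limit. A discrete loop equation, of the kind used in~\cite{BGG}, then fixes the density.

Third, we show that these two properties characterize the hard-wall sine process. Gibbs properties of determinantal processes were found by A.~I.~Bufetov~\cite{Buf}. Characterizations of continuous limiting processes through such properties or through loop equations appear in~\cite{KM,BH,Ass}.

Section~\ref{sec:process} introduces the point process and its limit shape. Section~\ref{sec:main} states and proves the main theorem. Section~\ref{sec:appl} treats reducible factors, rectangular diagrams and the exterior algebra of the Lie algebra. The Conclusion lists the cases left open, and Appendix~\ref{app:density} computes the density at the wall.

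\section{Point processes from tensor products for symplectic and orthogonal groups}\label{sec:process}

Let $G$ be one of the compact groups $\Spin_{2n+1}$, $\Sp_{2n}$, $\Spin_{2n}$, and let $V=\CC^d$ be its defining (vector) representation. We use the following data.
\[
\begin{array}{c|ccccc}
\text{type}&d&\eps&b&\rho_j&\fX\\ \hline
B&2n+1&1&1&n-j+\frac12&\frac12+\ZZ_{\ge0}\ \text{ or }\ \ZZ_{>0}\\[1mm]
C&2n&-1&1&n-j+1&\ZZ_{>0}\\[1mm]
D&2n&1&0&n-j&\ZZ_{\ge0}\ \text{ or }\ \frac12+\ZZ_{\ge0}
\end{array}
\]
Put $M=d-\eps=2\rho_1+1$. A highest weight $\nu$ is encoded by $\ell=\nu+\rho$ and by the configuration
\[
\cX(\nu)=\{|\ell_1|,\dots,|\ell_n|\}\subset\fX .
\]
The second choice of $\fX$ in types $B$ and $D$ corresponds to spinor weights. By the Weyl formula, $\dim V_\nu$ is proportional to $D(\ell)=\prod_{j<k}(\ell_j^2-\ell_k^2)\prod_j\ell_j^{\,b}$.

As in~\cite{NNS}, put $\eta(0)=1/\sqrt2$ and $\eta(x)=1$ for $x\ne0$. Let $\mathsf e_\theta(x)=\sin\theta x$ in types $B,C$, and $\mathsf e_\theta(x)=\eta(x)\cos\theta x$ in type $D$. For $\phi\in(0,\pi)$ the \emph{discrete hard-wall sine kernel} on $\fX$ is
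\begin{equation}\label{eq:kernel}
\KK_\phi(x,y)=\frac2\pi\int_0^\phi\mathsf e_\theta(x)\mathsf e_\theta(y)\,d\theta
=\eta(x)\eta(y)\left[\frac{\sin\phi(x-y)}{\pi(x-y)}+(-1)^b\,\frac{\sin\phi(x+y)}{\pi(x+y)}\right].
\end{equation}
The functions $\theta\mapsto\sqrt{2/\pi}\,\mathsf e_\theta(x)$, $x\in\fX$, form an orthonormal basis of $L^2(0,\pi)$. Hence $\KK_\phi$ is an orthogonal projection in $\ell^2(\fX)$.

\subsection{Limit shapes}
A sequence of highest weights $\lambda=\lambda(n)$ \emph{has limit shape} $\mu$ if $\lambda_1=O(n)$ and, with $\ell=\lambda+\rho$,
\[
\frac1{2n}\sum_{j=1}^n\bigl(\delta_{\ell_j/M}+\delta_{-\ell_j/M}\bigr)\longrightarrow\mu\qquad\text{weakly}.
\]
The measure $\mu$ is symmetric and has density at most $1$. Set
\[
\mathcal C_\mu(u)=\int\frac{\mu(dx)}{u-x},\qquad F_\mu(u)=\frac12\coth\frac{\mathcal C_\mu(u)}2=\frac12+\frac1{e^{\mathcal C_\mu(u)}-1}.
\]
By the Markov--Krein correspondence (see~\cite[Section~1.5]{BG}), $e^{\mathcal C_\mu}-1$ is the Cauchy transform of a compactly supported probability measure. Since $F_\mu$ is odd, it follows that
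\[
F_\mu(u)=u+H_\mu(u),\qquad H_\mu(u)=\int\frac{\sigma_\mu(dx)}{x-u},
\]
for a finite symmetric measure $\sigma_\mu\ge0$ with compact support.

We call $\mu$ \emph{trivial} if $\sigma_\mu=0$; this is the limit shape of $\lambda=0$. We call it \emph{rectangular} if $\sigma_\mu$ is a positive multiple of $\delta_0$. This is the limit shape of $\lambda=(k^n)$ with $k/M\to a>0$, for which $F_\mu(u)=u-a(a+\frac12)/u$.

\begin{dfn}
A pair of limit shapes $(\mu_1,\mu_2)$ is \emph{nondegenerate} if neither is trivial and they are not both rectangular.
\end{dfn}

Write $F_i,H_i,\sigma_i$ for the objects attached to $\mu_i$. The limit shape of a tensor product is the quantized free convolution $\mu=\mu_1\otimes\mu_2$ of~\cite{BG}. In our notation it is the operation that adds the functions $F_i^{-1}(z)-z$. By the subordination theorem~\cite{BB}, for $w$ in the upper half-plane $\CC_+$ the system
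\begin{equation}\label{eq:sub}
\omega_2=w+H_1(\omega_1),\qquad \omega_1=w+H_2(\omega_2)
\end{equation}
has a unique solution in $\CC_+^2$, and $F_\mu(w)=\omega_1+\omega_2-w$. We say that $\mu$ \emph{has density $\phi/\pi$ at the wall} if $\ii\,\mathcal C_\mu(\ii s)\to\phi$ as $s\downarrow0$. If the density of $\mu$ is continuous at $0$, this is its value there.

\begin{lemma}[Density at the wall]\label{lem:density}
For a nondegenerate pair the following are equivalent.
\begin{enumerate}
\item[(a)] The measure $\mu_1\otimes\mu_2$ has density $\phi/\pi\in(0,1)$ at the wall.
\item[(b)] For $w=0$ the system \eqref{eq:sub} has a solution $(\ii y_1,\ii y_2)$ with $y_1,y_2>0$.
\item[(c)] $\sigma_1(\{0\})<\sigma_2(\RR)$, $\ \sigma_2(\{0\})<\sigma_1(\RR)$, and $\int x^{-2}d\sigma_1\int x^{-2}d\sigma_2\in(1,\infty]$.
\end{enumerate}
When they hold,
\begin{equation}\label{eq:stable}
\cot\frac\phi2=2(y_1+y_2),\qquad |H_1'(\ii y_1)H_2'(\ii y_2)|<1 .
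\end{equation}
Moreover, \eqref{eq:sub} has no other solution in $\CC_+^2$ for $w=0$. For each $s_1>0$, its solutions with $w=\ii s$, $0\le s\le s_1$, lie in a compact subset of $\CC_+^2$.
\end{lemma}

The proof is given in Appendix~\ref{app:density}.

\subsection{Moves}
The product $V\otimes V_\nu$ is multiplicity free. We call $(\nu,e)$ a \emph{move} if $V_{\nu+e}$ occurs in it. Thus either $e=\pm e_j$ and $\nu+e$ is dominant, or we are in type $B$ with $e=0$ and $\nu_n>0$. The \emph{position} and the \emph{rate} of a move are
\[
\xi(\nu,e)=(\ell,e)+\tfrac12|e|^2,\qquad r(\nu,e)=\frac{\dim V_{\nu+e}}{\dim V_\nu}.
\]
If a particle jumps between $x$ and $x+1$, then $|\xi|=x+\frac12$. The reversed move $(\nu+e,-e)$ has position $-\xi$.

For a finite or infinite configuration $\cX\subset\fX$ and $y\ge1$ put
\[
\vartheta(y)=\sum_{x\in\cX}\int_{x-1/2}^{x+1/2}\frac{2y\,dt}{t^2+y^2}\in\Bigl[0,\pi+\frac1y\Bigr].
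\]
This is $\pi$ times the density of $\cX$ on the scale $y$. The first formula below is a form of the Perelomov--Popov formula~\cite{PP}.

\begin{lemma}\label{lem:PP}
Let $Q(u)=\prod_j(u^2-\ell_j^2)$. Then
\begin{equation}\label{eq:PP}
1+\sum_e\frac{r(\nu,e)}{u-\xi(\nu,e)}=\frac{u+b-\frac12}{u}\,\frac{Q(u+\frac12)}{Q(u-\frac12)}+\frac{\eps}{2u}.
\end{equation}
Consequently, uniformly in $n$, $\nu$ and $y\ge1$,
\begin{equation}\label{eq:apriori}
1+\sum_e\frac{r(\nu,e)}{\ii y-\xi(\nu,e)}=e^{-\ii\vartheta(y)}+O(1/y),\qquad \sum_{e:\,|\xi|\le y}r(\nu,e)\le Cy .\end{equation}
\end{lemma}

\begin{proof}
For generic real $\ell$, the first term on the right of \eqref{eq:PP} tends to $1$ at infinity. Its residues are $D(\ell\pm e_j)/D(\ell)$ at $\pm\ell_j+\frac12$ and $b-\frac12$ at $0$. The resulting partial fraction expansion extends by continuity to $\ell=\nu+\rho$. Non-dominant shifts contribute zero, except for the term $-1/u$ in type $B$ with $\nu_n=0$. So in type $B$ the sum over moves always exceeds the sum over all $\pm e_j$ by $1/u$, and in types $C,D$ the two sums agree. This gives \eqref{eq:PP}.

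For $u=\ii y$ the ratio of the two values of $Q$ equals $e^{-\ii\vartheta(y)}$. This proves the first part of \eqref{eq:apriori}, and the second follows by taking imaginary parts.
\end{proof}

\section{Main results}\label{sec:main}

\begin{thm}[Hard-wall universality]\label{thm:main}
Fix one of the types $B$, $C$, $D$. Let $\lambda^{(1)}(n)$ and $\lambda^{(2)}(n)$ be sequences of highest weights whose limit shapes $\mu_1,\mu_2$ form a nondegenerate pair. Suppose that $\mu_1\otimes\mu_2$ has density $\phi/\pi\in(0,1)$ at the wall. Let $W=V_{\lambda^{(1)}}\otimes V_{\lambda^{(2)}}$, and assume that the lattice $\fX$ of its components does not depend on $n$. Then, for all distinct $x_1,\dots,x_k\in\fX$,
\[
\lim_{n\to\infty}\PP_W\bigl(x_1,\dots,x_k\in\cX(\nu)\bigr)=\det\bigl[\KK_\phi(x_p,x_q)\bigr]_{p,q=1}^k .
\]
\end{thm}

We assume these hypotheses for the rest of the section, except in Proposition~\ref{prop:unique}, which does not need them. We write $W_i=V_{\lambda^{(i)}}$, and $\{i,j\}=\{1,2\}$ when $i,j$ label the factors. The notation $p\prec q$, or $p=O_\prec(q)$, means that $|p|\le C(\log M)^Cq$ for large $n$, with $C$ independent of $n$.

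\subsection{Perelomov--Popov matrices}
Operators on $V$ or on $W$ are extended by the identity to $V\otimes W$. Let $\tau$ be the normalized trace, $\|Y\|_2=\tau(Y^*Y)^{1/2}$, and $\|Y\|$ the operator norm. Put
\[
\pt{Y}=d^{-1}\Tr_VY\in\End W,\qquad \cM=\End_G(V\otimes W).
\]
Let $Y\mapsto Y^t$ be the transposition in the factor $\End V$ with respect to the invariant bilinear form. It is an involution that commutes with taking adjoints and preserves $\cM$. Also
\[
\|Y^t\|_2=\|Y\|_2,\qquad (Z_1YZ_2)^t=Z_1Y^tZ_2\quad\text{for }Z_1,Z_2\in\End W .
\]
In general it neither reverses products nor preserves the operator norm.

Choose a basis $T_a$ of the complexified Lie algebra consisting of Hermitian operators on $V$, with $\Tr T_aT_{a'}=2\delta_{aa'}$. Then
\begin{equation}\label{eq:fierz}
T_a^t=-T_a,\qquad \sum_aT_aYT_a=d\pt{Y}-\eps Y^t .
\end{equation}
Let $\pi_a^{(i)}$ be the action of $T_a$ on $W_i$. Define self-adjoint elements of $\cM$ by
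\[
A_i=\frac12+\frac1M\sum_aT_a\pi_a^{(i)},\qquad X=A_1+A_2-\frac12 .
\]
They satisfy $A_i^t=1-A_i$ and $X^t=1-X$.

Let $\Pi_\nu$ be the isotypic projections of $W$. Let $\Pi_{\nu,e}$ be the projection onto the part of type $\nu+e$ in $V\otimes\Pi_\nu W$. The Casimir element $\sum_aT_a^2$ acts on $V_\nu$ by $|\ell|^2-|\rho|^2$, and $2MX$ is the difference of its actions on $V\otimes W$ and on $W$. Therefore
\begin{equation}\label{eq:spec}
X=\frac1M\sum_{\nu,e}\xi(\nu,e)\,\Pi_{\nu,e},\qquad \pt{\Pi_{\nu,e}}=\frac{r(\nu,e)}d\,\Pi_\nu,\qquad \tau(\Pi_\nu)=\PP_W(\nu).
\end{equation}
The same description applies to $A_i$, with $W_i$ in place of $W$. Hence $\|A_i\|\le C$, each $\pt{f(A_i)}$ is a scalar, and \eqref{eq:PP} gives
\begin{equation}\label{eq:Aconv}
\tau\bigl((u-A_i)^{-1}\bigr)\longrightarrow e^{\mathcal C_{\mu_i}(u)}-1=\frac1{F_i(u)-\frac12}\qquad\text{locally uniformly in }\CC_+ .
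\end{equation}

Let $R=R(w)=(w-X)^{-1}$. For $Y\in\cM$ we write $\delta_jY=\sum Y'\otimes Y''$ to mean that
\[
[\pi_a^{(j)},Y]=\sum Y'T_aY''\qquad\text{for all }a.
\]
This notation obeys the Leibniz rule. Since $A_j$ commutes with $T_a+\pi_a^{(j)}$, we have
\begin{equation}\label{eq:delta}
\begin{gathered}
\delta_jf(A_i)=0,\qquad \delta_jf(A_j)=f(A_j)\otimes1-1\otimes f(A_j),\\
\delta_jR=RA_j\otimes R-R\otimes A_jR=R\otimes A_iR-RA_i\otimes R+R\otimes1-1\otimes R .
\end{gathered}
\end{equation}
Finally, put $\Delta(Y)=\|\pt{Y}-\tau(Y)\|_2$.

\begin{lemma}\label{lem:exact}
For $Y\in\cM$ and any function $f$,
\begin{gather}
\pt{Yf(X)}=\pt{f(X)Y},\label{eq:cyc}\\
(YX)^t=-XY^t+\frac dM\pt{Y}-\frac\eps MY.\label{eq:tX}
\end{gather}
If $\delta_jY=\sum Y'\otimes Y''$, then also
\begin{gather}
(YA_j)^t=A_j^tY^t-\frac dM\sum(Y')^t\pt{Y''}+\frac\eps M\sum\bigl(Y'(Y'')^t\bigr)^t,\label{eq:tA}\\
\Bigl|\sum\tau\bigl(\pt{Y'}\pt{Y''}\bigr)\Bigr|\le\frac1d\sum\|Y'\|_2\|Y''\|_2,\label{eq:SD}\\
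\Delta(Y)\le\frac CM\sum\bigl\|(Y')^t(Y'')^t\bigr\|_2 .\label{eq:poincare}
\end{gather}
\end{lemma}

\begin{proof}
The Casimir operator of $V\otimes W$ commutes with $Y$, and that of $W$ commutes with $\pt Y$. So $\pt{[X,Y]}=0$ for all $Y\in\cM$, which implies \eqref{eq:cyc}.

Write $\pi_a=\pi_a^{(j)}$. Since $(ZT_a)^t=-T_aZ^t$ for every $Z$, we have
\[
(YT_a\pi_a)^t=-T_aY^t\pi_a=-T_a\pi_aY^t-\bigl([\pi_a,Y]T_a\bigr)^t .
\]
Summing over $a$ and using \eqref{eq:fierz} gives \eqref{eq:tA}. The same computation with $\pi_a=\pi_a^{(1)}+\pi_a^{(2)}$, for which $[\pi_a,Y]=YT_a-T_aY$, gives \eqref{eq:tX}.

Next, $\tau(T_a[\pi_a^{(j)},Y])=0$. Summing over $a$ yields the Schwinger--Dyson equation
\[
d\sum\tau\bigl(\pt{Y'}\pt{Y''}\bigr)=\eps\sum\tau\bigl((Y')^tY''\bigr),
\]
and \eqref{eq:SD} follows.

For \eqref{eq:poincare}, let $G$ act on $\End W$ by conjugation in the factor $W_j$ only. The average of $\pt Y$ under this action commutes with $G\times G$, so it is the scalar $\tau(Y)$. Every nontrivial constituent of the action has an integral highest weight, and hence Casimir eigenvalue at least $2\rho_1+1=M$. Thus
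\[
\Delta(Y)^2\le\frac1M\sum_a\bigl\|[\pi_a^{(j)},\pt Y]\bigr\|_2^2 .
\]
On elementary tensors one checks that $\pt{Y'T_aY''}=-\pt{T_a(Y')^t(Y'')^t}$. Bessel's inequality gives $\sum_a\|\pt{T_aZ}\|_2^2\le\frac2d\|Z\|_2^2$ for every $Z$, and \eqref{eq:poincare} follows.
\end{proof}

\subsection{Partial transposes and concentration}
For $w\notin\RR$ define
\begin{equation}\label{eq:omega}
m=\tau(R),\qquad \omega_i=\frac{1+\tau(A_iR)}m=w+\frac12-\frac{\tau(A_jR)}m,\qquad\text{so that}\quad \omega_1+\omega_2=w+\frac12+\frac1m .
\end{equation}
From now on $\omega_i$ denotes these finite-$n$ quantities. Fix $s_1$ so large that $|\omega_i(\ii s_1)-\ii s_1|\le s_1/2$ for all $n$. By Lemma~\ref{lem:density} we can fix a compact set $\cK\subset\CC_+$ whose interior contains this disc and both components of every solution of \eqref{eq:sub} with $w=\ii s$, $0\le s\le s_1$.

An \emph{admissible function of $A_i$} is an operator $p(A_i)\prod_l(u_l-A_i)^{-1}$ with $u_l\in\cK\cup\overline\cK$. It may depend on $n$, but the number of factors and the degree and coefficients of the polynomial $p$ must stay bounded. The estimates below are uniform in
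\[
w=\pm\ii s,\qquad M^{-3/5}\le s\le s_1 .
\]

\begin{lemma}\label{lem:norms}
Let $Z\in\cM$, and let $f$ be an admissible function of $A_i$. Then
\begin{enumerate}
\item $\|R\|_2^2\le C/s$, $\ \tau(|R|)\prec1$, and $\|\pt{ZR}\|=\|\pt{RZ}\|\prec\|Z\|$;
\item $\|(ZR)^t\|\prec s^{-1}(\|Z\|+\|Z^t\|)$;
\item $\|f^t\|\le C$, and $\|Y^t\|\prec s^{-1}$ for $Y=fR$, $Rf$, $fRA_i$, $A_iRf$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:spec} and \eqref{eq:apriori}, a dyadic summation gives $\|\pt{|R|^2}\|\le C/s$ and $\|\pt{|R|}\|\le C\log M$. Write $R=R_1R_2$, where $R_1,R_2$ are functions of $X$ of modulus $|R|^{1/2}$. By \eqref{eq:cyc} and the Cauchy--Schwarz inequality for the completely positive map $\pt{\cdot}$,
\[
\|\pt{ZR}\|=\|\pt{R_2ZR_1}\|\le\|Z\|\,\|\pt{|R|}\|.
\]
This proves (1).

Applying \eqref{eq:tX} to $Y=ZR$ gives
\begin{equation}\label{eq:tR}
(ZR)^t=-R(-w)\Bigl(Z^t+\frac dM\pt{ZR}-\frac\eps MZR\Bigr),
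\end{equation}
which implies (2).

The identities \eqref{eq:tX} and \eqref{eq:tR} hold equally for $A_i$ acting on $V\otimes W_i$. Hence $\|f^t\|\le C$, by induction on the degree and on the number of factors. Part (2) now covers $Y=fR$. The cases $Rf$ and $A_iRf$ follow from $fR$ and $fRA_i$ by taking adjoints. Since $RA_i=R(w+\frac12-A_j)-1$, it remains to bound
\[
U(w)=(fR(w)A_j)^t,\qquad \mathsf u=\max_\pm\|U(\pm w)\| .
\]
Put $g=\frac dM\pt R$ and $g'=\frac dM\pt{A_jR}$. Apply \eqref{eq:tA} to $Y=fR$, with the first form of $\delta_jR$:
\begin{equation}\label{eq:U}
U(w)(1+g)=A_j^t(fR)^t+(fR)^tg'+\frac\eps M\Bigl[\bigl(fRA_jR^t\bigr)^t-\bigl(fR(A_jR)^t\bigr)^t\Bigr].
\end{equation}
By \eqref{eq:apriori}, the operator $1+g$ differs from a unitary by $O(1/(Ms))$. The first two terms on the right have norm $\prec s^{-1}$. For the other two, \eqref{eq:tR} and the resolvent identity give
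\begin{align*}
R^t&=-R(-w)(1+g)+\frac{\eps}{2Mw}\bigl(R(-w)-R(w)\bigr),\\
R(A_jR)^t&=\frac{R(w)-R(-w)}{2w}\Bigl(1+g'-A_j-\frac\eps MA_jR(w)\Bigr).
\end{align*}
Substitute these into \eqref{eq:U}. The factors $g,g'\in\End W$ stand on the right and can be pulled out of the transposition. Part (2), with $Z=fR(\pm w)A_j$ and with $Z=f$, then shows that the bracket has norm $\prec s^{-1}(\mathsf u+s^{-1})$. So $\mathsf u\prec s^{-1}+\mathsf u/(Ms)$, and therefore $\mathsf u\prec s^{-1}$.
\end{proof}

\begin{lemma}\label{lem:var}
Let $f_0,f_1$ be admissible functions of the same $A_i$, let $h$ be an admissible function of $A_1$, and let $R_0\in\{R,R^*\}$. Then
\[
\Delta(f_0Rf_1)\prec\frac1{Ms^{3/2}},\qquad
\Delta(f_0RhR_0f_1)\prec\frac1{Ms^{3/2}}+\frac{\|RhR_0\|_2}{Ms}.
\]
\end{lemma}

\begin{proof}
Use \eqref{eq:poincare} with the second form of $\delta_jR$ in \eqref{eq:delta}. In every term $Y'\otimes Y''$, one of the two factors is among
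\[
f_0,\quad f_0R,\quad f_0RA_i,\quad f_1,\quad Rf_1,\quad A_iRf_1,\quad R_0f_1,\quad A_iR_0f_1 .
\]
Its transpose has operator norm $\prec s^{-1}$ by Lemma~\ref{lem:norms}. The other factor either contains one resolvent and has $\|\cdot\|_2$-norm at most $Cs^{-1/2}$, or contains $RhR_0$ and has $\|\cdot\|_2$-norm at most $C\|RhR_0\|_2$. Transposition preserves these norms.
\end{proof}

\subsection{Local law and eigenstate thermalization}
Put $S_i=(\omega_i-A_i)^{-1}$ and $\cE=M^{-2}s^{-3}+(Ms)^{-1}$. In our range $\cE\le2M^{-1/5}$.

\begin{prop}[Local law]\label{prop:local}
For $w=\ii s$ and large $n$ we have $\omega_1,\omega_2\in\cK$, and
\begin{equation}\label{eq:local}
\tau(fR)=\tau(fS_i)+O_\prec(\cE)
\end{equation}
for every admissible function $f$ of $A_i$. If in addition $s\to0$, then $\omega_i\to\ii y_i$ and $1+m\to e^{-\ii\phi}$.
\end{prop}

\begin{proof}
We repeatedly use the inequality
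\begin{equation}\label{eq:cov}
\bigl|\tau(\pt{Y'}\pt{Y''})-\tau(Y')\tau(Y'')\bigr|\le\Delta(Y')\Delta(Y'').
\end{equation}
Apply \eqref{eq:SD} to $Y=Rf$. By \eqref{eq:delta} and Lemmas~\ref{lem:norms} and~\ref{lem:var},
\begin{equation}\label{eq:SD1}
m\Bigl[\tau(f)-\tau\bigl((\omega_i-A_i)fR\bigr)\Bigr]\prec\cE .
\end{equation}
Suppose that $\omega_1,\omega_2\in\cK$. Then $1/m$ is bounded by \eqref{eq:omega}, and replacing $f$ by $fS_i$ gives \eqref{eq:local}. Taking $f=1$ and using \eqref{eq:Aconv} and \eqref{eq:omega}, we get
\[
\omega_1+\omega_2-w=F_i(\omega_i)+o(1),\qquad i=1,2 .
\]
So every limit point of such triples $(w,\omega_1,\omega_2)$, as $n\to\infty$, solves \eqref{eq:sub}.

At $s=s_1$ the pair $(\omega_1,\omega_2)$ lies in the interior of $\cK^2$, and it depends continuously on $s$. If it reached the boundary of $\cK^2$ for infinitely many $n$, we would obtain a solution of \eqref{eq:sub} on that boundary. This contradicts the choice of $\cK$.

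When $s\to0$, the only possible limit point is $(\ii y_1,\ii y_2)$. Then $1/m\to\frac\ii2\cot\frac\phi2-\frac12$ by \eqref{eq:stable}, which means that $1+m\to e^{-\ii\phi}$.
\end{proof}

The spectral projection of $X$ that corresponds to one bond near the wall has trace $O(1/M)$. To see it, we need a $\|\cdot\|_2$-estimate better than $M^{-1/2}$. The next proposition provides one.

\begin{prop}[Eigenstate thermalization]\label{prop:ETH}
Let $\Pi$ be the spectral projection of $X$ on $[-M^{-5/9},M^{-5/9}]$. There are bounded real numbers $\beta_1,\beta_2$, depending on $n$, such that $\beta_2-\beta_1^2$ has a positive limit and
\[
\bigl\|\Pi(A_1^k-\beta_k)\Pi\bigr\|_2\prec M^{-5/9},\qquad k=1,2 .
\]
\end{prop}

\begin{proof}
Take $s=M^{-5/9}$ and $w=\ii s$, so that $\cE\le2M^{-1/3}$. Put
\[
\beta_k=\frac{\tau(A_1^k|S_1|^2)}{\tau(|S_1|^2)},\qquad h=A_1^k-\beta_k,\qquad \Theta=\tau\bigl((\Im R)\,h\,(\Im R)\,h\bigr).
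\]
By \eqref{eq:Aconv} the spectral measure of $A_1$ converges. Its limit is not a point mass, because $\mu_1$ is not trivial. The number $\beta_2-\beta_1^2$ tends to the variance of this limit reweighted by $|\ii y_1-x|^{-2}$, which is positive.

Since $-\Im R=s|R|^2\ge\Pi/(2s)$, we have
\[
\|\Pi h\Pi\|_2^2\le4s^2\Theta,\qquad \|RhR_0\|_2^2=s^{-2}\Theta\quad\text{for }R_0\in\{R,R^*\}.
\]
So it is enough to prove that $\Theta\prec1$. Put $\Lambda(Z)=\tau(RhR_0Z)$ and $\Xi=1+\sqrt\Theta$. Because
\[
\Theta=\tfrac12\Re\bigl[\tau(RhR^*h)-\tau(RhRh)\bigr],
\]
it suffices to show that $\Lambda(h)\prec\Xi$ for both choices of $R_0$. Let $\omega_i^0$ and $S_i^0$ be the quantities attached to $R_0$.

\medskip\noindent\emph{Step 1: The equation for $\Lambda$.}
Let $f$ be an admissible function of $A_i$. Apply \eqref{eq:SD} to $Y=RhR_0f$, using $\delta_j$. The right-hand side is at most
\[
CM^{-1}\bigl(s^{-3/2}\sqrt\Theta+s^{-1}\bigr)\le C\,\Xi.
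\]
On the left, the terms with one resolvent in each factor are multiples of $R\otimes hR_0f$ and $Rh\otimes R_0f$. For these, $\tau(\pt{Y'}\pt{Y''})=\tau(\pt{Y'}Y'')\prec1$ by Lemma~\ref{lem:norms}(1). The remaining terms are
\[
R\otimes A_iY-RA_i\otimes Y-1\otimes Y+RhR_0\otimes A_iR_0f-RhR_0A_i\otimes R_0f+RhR_0\otimes f .
\]
By \eqref{eq:cov} and Lemma~\ref{lem:var}, they factorize with an error
\[
\prec M^{-2}s^{-3}+M^{-2}s^{-7/2}\sqrt\Theta=M^{-1/3}+M^{-1/18}\sqrt\Theta\le\Xi .
\]
We obtain
\[
-m\Lambda\bigl((\omega_i-A_i)f\bigr)+\Lambda(1)\bigl[\tau(A_ifR_0)+\tau(f)\bigr]-\Lambda(A_i)\tau(fR_0)\prec\Xi .
\]
Now \eqref{eq:local}, or its complex conjugate, turns this into
\begin{equation}\label{eq:SD2}
m\Lambda\bigl((\omega_i-A_i)f\bigr)=\Lambda(\omega_i^0-A_i)\,\tau(fS_i^0)+O_\prec\bigl(\Xi+\cE|\Lambda(1)|+\cE|\Lambda(A_i)|\bigr).
\end{equation}

\medskip\noindent\emph{Step 2: The case $R_0=R$.}
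Put $\alpha_0=\Lambda(1)/m$ and $\alpha_i=\Lambda(\omega_i-A_i)$. By \eqref{eq:omega},
\[
\alpha_1+\alpha_2=\alpha_0+\tau(Rh)=\alpha_0+O_\prec(1).
\]
Take $f=S_i$ in \eqref{eq:SD2}. By \eqref{eq:Aconv} and Proposition~\ref{prop:local}, $\tau(S_i^2)/m^2\to1+H_i'(\ii y_i)$. Hence
\[
(1+o(1))\,\alpha_0=\bigl(1+H_i'(\ii y_i)+o(1)\bigr)\alpha_i+O_\prec(\Xi),\qquad i=1,2 .
\]
The limiting homogeneous system reduces to $\alpha_2=H_1'(\ii y_1)\alpha_1$, $\alpha_1=H_2'(\ii y_2)\alpha_2$. It is nonsingular by \eqref{eq:stable}. Therefore $\alpha_0,\alpha_1,\alpha_2\prec\Xi$, and \eqref{eq:SD2} with $i=1$, $f=hS_1$ gives $\Lambda(h)\prec\Xi$.

\medskip\noindent\emph{Step 3: The case $R_0=R^*$.}
The choice of $\beta_k$ gives $\tau(hS_1S_1^*)=0$, and hence $\Im\tau(hS_1)=0$. By \eqref{eq:local},
\[
\Lambda(1)=-s^{-1}\Im\tau(hR)\prec\cE/s .
\]
Take $i=1$ and $f=1$ in \eqref{eq:SD2}. Since $m-\tau(S_1^*)\to-2\ii\sin\phi\ne0$, we can solve for $\Lambda(A_1)$ and get $\Lambda(A_1)\prec\Xi+\cE/s$. Finally take $f=hS_1$. The main term on the right of \eqref{eq:SD2} vanishes, so
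\[
\Lambda(h)\prec\Xi+\cE^2/s\le\Xi+4M^{-1/9}.\qedhere
\]
\end{proof}

\subsection{Detailed balance near the wall}
Call a move \emph{near} if $e\ne0$ and $|\xi|\le M^{3/7}$, and \emph{far} if $|\xi|>M^{4/9}$. For large $n$, a near move and a far move involve distant particles. They can be performed in either order, and neither changes the position of the other.

\begin{prop}[Detailed balance]\label{prop:balance}
Let $\Phi=\Phi_n$ be functions on moves that vanish except on near moves. Suppose that, whenever $(\nu,e)$ is near with position $\xi$ and $(\nu,e')$ is far,
\[
|\Phi(\nu,e)|\le\frac C{1+|\xi|},\qquad |\Phi(\nu+e',e)-\Phi(\nu,e)|\le\frac{CM^{-1/9}}{1+|\xi|}.
\]
Then
\[
\EE_W\sum_er(\nu,e)\bigl[\Phi(\nu,e)-\Phi(\nu+e,-e)\bigr]\prec M^{-1/18}.
\]
\end{prop}

\begin{proof}
For $(\nu,e)$ near and $(\nu,e')$ far, with positions $\xi$ and $\xi'$, put $\nu'=\nu+e+e'$ and
\[
q(\nu,e,e')=d\,\|\Pi_{\nu',-e'}A_1\Pi_{\nu,e}\|_2^2 .
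\]

We first compute the marginal of $q$. Since $A_1$ preserves the isotypic components of $V\otimes W$,
\[
\sum_{e'}q(\nu,e,e')=d\,\tau\bigl(\Pi_{\nu,e}A_1(1-\Pi)A_1\bigr).
\]
Put $v=\beta_2-\beta_1^2$. By Proposition~\ref{prop:ETH},
\[
\Pi A_1(1-\Pi)A_1\Pi=\Pi A_1^2\Pi-(\Pi A_1\Pi)^2=v\Pi+Z,\qquad \|Z\|_2\prec M^{-5/9}.
\]
By \eqref{eq:apriori}, the projections $\Pi_{\nu,e}$ with $|\xi|\le y$ have total trace at most $Cy/d$, for $y\ge1$. So the Cauchy--Schwarz inequality gives
\[
\sum_{\nu,e:\,|\xi|\le y}d\,|\tau(\Pi_{\nu,e}Z)|\prec M^{-1/18}\sqrt y .
\]
Summing over dyadic $y$ and using \eqref{eq:spec}, we find
\begin{equation}\label{eq:marginal}
\sum_{(\nu,e)\text{ near}}\frac1{1+|\xi|}\Bigl|\sum_{e'}q(\nu,e,e')-v\,\PP_W(\nu)\,r(\nu,e)\Bigr|\prec M^{-1/18}.
\end{equation}
In particular, $\sum q(\nu,e,e')/(1+|\xi|)\prec1$.

Next we show that $q$ is almost symmetric. There are exactly two paths of length two from $\nu$ to $\nu'$. Hence $Y=\Pi_{\nu'}A_1\Pi_\nu$ is the orthogonal sum of
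\[
Y_1=\Pi_{\nu',-e'}A_1\Pi_{\nu,e}\qquad\text{and}\qquad Y_2=\Pi_{\nu',-e}A_1\Pi_{\nu,e'} .
\]
As $\nu\ne\nu'$, we have $\pt Y=0$ and $Y^t=-Y$. So \eqref{eq:tX} reads
\[
(\xi Y_1+\xi'Y_2)^t=-(\xi'+\eps)Y_1-(\xi+\eps)Y_2 .
\]
Subtracting $\xi'Y^t=-\xi'Y$ gives $(\xi-\xi')Y_1^t=-\eps Y_1-(\xi-\xi'+\eps)Y_2$. Comparing norms, we obtain
\[
(\xi-\xi'-\eps)\|Y_1\|_2^2=(\xi-\xi'+\eps)\|Y_2\|_2^2 .
\]
(This also reflects Young's orthogonal form for the Brauer algebra~\cite{Naz}.) Since $d\|Y_2^*\|_2^2=q(\nu',-e,-e')$, it follows that
\[
q(\nu,e,e')=\bigl(1+O(M^{-4/9})\bigr)\,q(\nu',-e,-e').
\]

The map $(\nu,e,e')\mapsto(\nu',-e,-e')$ is an involution on our set of triples. Therefore
\[
\sum q(\nu,e,e')\bigl[\Phi(\nu,e)-\Phi(\nu+e+e',-e)\bigr]\prec M^{-4/9}.
\]
Replacing $\Phi(\nu+e+e',-e)$ by $\Phi(\nu+e,-e)$ costs $O_\prec(M^{-1/9})$. We conclude by \eqref{eq:marginal}, since $v$ has a positive limit.
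\end{proof}

Put $\varpi(x)=x$ in types $B,C$, and $\varpi(x)=\eta(x)$ in type $D$. For a random $\cX\subset\fX$, let $\mathcal F_L$ be the $\sigma$-algebra generated by $\cX\cap(L,\infty)$ and by the number of particles in $[0,L]$.

\begin{dfn}
A probability measure on the subsets of $\fX$ is \emph{Gibbs} if, for every $L$, the conditional law of $\cX\cap[0,L]=\{x_1,\dots,x_k\}$ given $\mathcal F_L$ is the orthogonal polynomial ensemble
\begin{equation}\label{eq:gibbs}
\frac1{\mathcal Z}\prod_{p<q}(x_p^2-x_q^2)^2\prod_{p=1}^k\Bigl[\varpi(x_p)\prod_{z\in\cX,\,z>L}\Bigl(1-\frac{x_p^2}{z^2}\Bigr)\Bigr]^2 .
\end{equation}
\end{dfn}

\begin{prop}\label{prop:limit}
Every weak limit point of the laws of $\cX(\nu)$ on $\{0,1\}^\fX$ is Gibbs. Under it, $\vartheta(y)\to\phi$ almost surely as $y\to\infty$.
\end{prop}

\begin{proof}
Fix $x\in\fX$. On the event $\{x\in\cX,\ x+1\notin\cX\}$, the rate of the jump $x\to x+1$ is
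\[
\varrho(\cX)=\frac{(x+1)^b}{x^b}\prod_{z\in\cX\setminus\{x\}}\frac{(x+1)^2-z^2}{x^2-z^2}.
\]
This is a positive continuous function, also for infinite $\cX$. The jump is realized by $\eta(x)^{-2}$ moves: two if $x=0$, and one otherwise. The opposite jump is realized by one move.

Let $\zeta$ depend on finitely many sites. Apply Proposition~\ref{prop:balance} with $\Phi=\zeta(\cX(\nu))$ on the moves $x\to x+1$ and $\Phi=0$ otherwise. In the limit,
\[
\eta(x)^{-2}\,\EE\bigl[\varrho(\cX)\zeta(\cX);\,x\in\cX,\ x+1\notin\cX\bigr]
=\EE\bigl[\varrho(\cX')^{-1}\zeta(\cX');\,x\notin\cX,\ x+1\in\cX\bigr],
\]
where $\cX'$ is obtained from $\cX$ by the jump $x+1\to x$. Thus the jump $x\to x+1$ has Radon--Nikodym derivative $\eta(x)^{-2}\varrho^2$. This is the corresponding ratio of the weights \eqref{eq:gibbs}. Such jumps and their inverses connect all $k$-point subsets of $\fX\cap[0,L]$, so the limit is Gibbs.

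We turn to the density. Fix $y\ge1$ and put
\[
y'=M^{2/5},\qquad \zeta(\nu)=\cos\vartheta(y)-\cos\phi,\qquad \psi(\xi)=\frac\xi{\xi^2+y^2}-\frac\xi{\xi^2+y'^2}.
\]
The real part of \eqref{eq:apriori} gives
\[
\sum_er(\nu,e)\psi(\xi)=\cos\vartheta(y')-\cos\vartheta(y)+O(1/y).
\]
Since $|\psi(\xi)|\le y'^2|\xi|^{-3}$ and $\psi(0)=0$, the moves that are not near contribute $O(y'^2M^{-6/7})=o(1)$. By Proposition~\ref{prop:local} and Lemma~\ref{lem:var} at $s=M^{-3/5}$, we have $\cos\vartheta(y')\to\cos\phi$ in $L^2(\PP_W)$. Consequently,
\begin{equation}\label{eq:loop}
\EE_W\zeta^2=-\EE_W\sum_{e\text{ near}}r(\nu,e)\psi(\xi)\zeta(\nu)+O(1/y)+o(1).
\end{equation}

A move at position $\xi$ changes $\zeta$ by at most $C/(\xi^2+y^2)$. So Proposition~\ref{prop:balance} applies to $\Phi=\zeta(\nu)\psi(\xi)$, restricted to near moves. As $\psi$ is odd, the expectation on the right of \eqref{eq:loop} equals
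\[
\frac12\,\EE_W\sum_{e\text{ near}}r(\nu,e)\psi(\xi)\bigl[\zeta(\nu)-\zeta(\nu+e)\bigr]+o(1)=O(y^{-2})+o(1),
\]
where we used \eqref{eq:apriori} again.

The function $\vartheta(y)$ is continuous on $\{0,1\}^\fX$. Hence the limit satisfies $\EE(\cos\vartheta(y)-\cos\phi)^2\le C/y$ for all $y\ge1$. By the Borel--Cantelli lemma, $\vartheta(k^2)\to\phi$ almost surely as $k\to\infty$. The bound $|\vartheta'(y)|\le\vartheta(y)/y$ extends the convergence to all $y$.
\end{proof}

\subsection{Identification of the limit}

\begin{prop}\label{prop:unique}
Let $\phi\in(0,\pi)$. A Gibbs measure under which $\vartheta(y)\to\phi$ almost surely is the determinantal process with kernel $\KK_\phi$.
\end{prop}

\begin{proof}
Consider the random Lagrange interpolation kernel and its mean,
\[
\mathsf L(x,y)=\mathbf 1_{y\in\cX}\,\frac{\varpi(x)}{\varpi(y)}\prod_{z\in\cX\setminus\{y\}}\frac{x^2-z^2}{y^2-z^2},\qquad \Gamma(x,y)=\EE\,\mathsf L(x,y).
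\]
The weight \eqref{eq:gibbs} is the square of a determinant $\det[\varphi_p(x_q)]$ with orthonormal $\varphi_p$. For $y\in\cX$, replacing $y$ by $x$ multiplies this determinant by $\mathsf L(x,y)$. This has two consequences. First, $\EE\,\mathsf L(x,y)^2\le1$. Second, by the Cauchy--Binet formula,
\[
\EE[\mathsf L(x,y)\mid\mathcal F_L]=\sum_p\varphi_p(x)\varphi_p(y)=:K_L(x,y),\qquad x,y\le L .
\]
Here $K_L$ is the correlation kernel of \eqref{eq:gibbs}, and it is an orthogonal projection. Thus $\Gamma$ is a symmetric operator with $0\le\Gamma\le1$.

It suffices to prove that $\Gamma=\KK_\phi$. Indeed, $\Gamma$ is then a projection, so
\[
\EE\sum_{x\le L}\bigl(K_L(x,y)-\Gamma(x,y)\bigr)^2=\Gamma(y,y)-\sum_{x\le L}\Gamma(x,y)^2\longrightarrow0\qquad(L\to\infty).
\]
The correlation functions equal $\EE\det[K_L(x_p,x_q)]$ for every large $L$, and hence equal $\det[\KK_\phi(x_p,x_q)]$.

We use the following fact. Let $E$ be an entire function of exponential type at most $\alpha<\pi$ that is polynomially bounded on a lattice $c+\ZZ$. Let $k(x)=\int\chi(\theta)e^{\ii\theta x}d\theta$, where $\chi$ is smooth with compact support in $(\alpha,2\pi-\alpha)+2\pi\ZZ$. Then
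\begin{equation}\label{eq:PW}
\sum_{x\in c+\ZZ}k(x)E(x)=0 .
\end{equation}
Indeed, Cartwright's theorem~\cite[Chapter~10]{Boas} states that a function of type less than $\pi$ that is bounded on the lattice is bounded on $\RR$. Applying it after subtracting a Taylor polynomial and dividing by a power, we see that $E$ is polynomially bounded on $\RR$. By the Paley--Wiener--Schwartz theorem its spectrum lies in $[-\alpha,\alpha]$. So $kE$ is a Schwartz function whose spectrum avoids $2\pi\ZZ$, and \eqref{eq:PW} follows by Poisson summation.

Let $\mathsf Q(u)=\prod_{z\in\cX}(1-u^2/z^2)$, where the factor for $z=0$ is read as $u^2$. Let $\widetilde{\mathsf Q}$ be the same product over $\fX\setminus\cX$. We have $|\mathsf Q(u)|\le|\mathsf Q(\ii|u|)|$ and
\[
\frac d{dy}\log|\mathsf Q(\ii y)|=\vartheta(y)+O(1/y)\longrightarrow\phi .
\]
So $\mathsf Q$ almost surely has exponential type at most $\phi$. In the same way, $\widetilde{\mathsf Q}$ has type at most $\pi-\phi$. The second moment bound shows that $\mathsf L$ is almost surely polynomially bounded in each variable.

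For $\chi\in C_c^\infty(0,\pi)$ put $k_\chi=\int\chi(\theta)\mathsf e_\theta\,d\theta$. As a function of $x$, $\mathsf L(x,y)$ is $\varpi(x)$ times an even entire function of type at most $\phi$. For even $\Psi$ we have
\[
\sum_{x\in\fX}\eta(x)^2\Psi(x)=\frac12\sum_{x\in\fX\cup(-\fX)}\Psi(x),
\]
and in types $B,C$ our summands vanish at $0$. Hence \eqref{eq:PW} gives $\sum_xk_\chi(x)\mathsf L(x,y)=0$ when $\chi$ is supported in $(\phi,\pi)$. Taking expectations, $\Gamma k_\chi=0$ for such $\chi$.

For the low frequencies we use the holes. Up to a constant, $\mathsf Q\widetilde{\mathsf Q}$ equals $u^{-1}\sin\pi u$, $\cos\pi u$ or $u\sin\pi u$, according to the lattice. Differentiating this identity with respect to $u^2$ at the points of $\fX$, we obtain
\[
\delta_{xy}-\mathsf L(x,y)=\mathbf 1_{x\notin\cX}\,\frac{\widetilde\varpi(y)}{\widetilde\varpi(x)}\prod_{z\in\fX\setminus\cX,\ z\ne x}\frac{y^2-z^2}{x^2-z^2},
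\]
where
\[
\widetilde\varpi(y)=\begin{cases}
y\cos\pi y,&\fX=\ZZ_{>0},\\
y^{1-b}\sin\pi y,&\fX=\frac12+\ZZ_{\ge0},\\
\eta(y)\cos\pi y,&\fX=\ZZ_{\ge0}.
\end{cases}
\]
As a function of $y$, the right-hand side has the parity of $\mathsf e_\theta$. On the lattice it equals $\eta(y)e^{\ii\pi y}$ times an entire function of type at most $\pi-\phi$. So \eqref{eq:PW}, with $\alpha=\pi-\phi$, gives $(1-\Gamma)k_\chi=0$ when $\chi$ is supported in $(0,\phi)$.

The two families of functions $k_\chi$ are dense in the kernel and in the range of $\KK_\phi$, respectively. Hence $\Gamma=\KK_\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The space $\{0,1\}^\fX$ is compact. By Propositions~\ref{prop:limit} and~\ref{prop:unique}, the only limit point of the laws of $\cX(\nu)$ is the determinantal process with kernel $\KK_\phi$.
\end{proof}

\section{Applications}\label{sec:appl}

Throughout this section the lattice $\fX$ is assumed not to depend on $n$.

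\subsection{Reducible factors and skew Howe duality}
Theorem~\ref{thm:main} uses only the limit shapes of the factors. It therefore turns any law of large numbers into a local limit theorem.

\begin{prop}\label{prop:reducible}
Let $W_1(n),W_2(n)$ be arbitrary finite-dimensional representations. Suppose that, under $\PP_{W_i}$, the ratio $\lambda_1/n$ is tight and the empirical measure of $\lambda$ converges in probability to a deterministic $\mu_i$. If $(\mu_1,\mu_2)$ satisfies the hypotheses of Theorem~\ref{thm:main}, then its conclusion holds for $W_1\otimes W_2$.
\end{prop}

\begin{proof}
The measure $\PP_{W_1\otimes W_2}$ is the mixture of the measures $\PP_{V_{\lambda^{(1)}}\otimes V_{\lambda^{(2)}}}$ over independent $\lambda^{(i)}$ with laws $\PP_{W_i}$. By Skorokhod's representation, every subsequence has a further subsequence along which $\lambda^{(i)}$ almost surely has limit shape $\mu_i$. The proof of Theorem~\ref{thm:main} applies along any subsequence of ranks. Dominated convergence finishes the proof.
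\end{proof}

Splitting $(\bigwedge\CC^{2n})^{\otimes k}$ into two halves, with $k/n\to c\in(0,\infty)$, and using the limit shape from~\cite{NPS}, we recover the hard-wall limit for skew $(\Sp_{2n},\Sp_{2k})$ Howe duality \cite[Proposition~4.6]{NNS}.

\begin{remark}
By the law of large numbers of~\cite{BG}, Proposition~\ref{prop:reducible} covers any fixed number of irreducible factors with nontrivial limit shapes and piecewise continuous limiting profiles. With three or more factors, only the condition on the density remains.

The reason is that $\mu=\mu_1\otimes\mu_2$ is neither trivial nor rectangular when $\mu_1,\mu_2$ are nontrivial. Indeed, by \eqref{eq:sub}, $H_\mu$ is the sum of the two nonzero Nevanlinna functions $\omega_i(w)-w$. If $H_\mu(w)=-c/w$, both would be multiples of $1/w$. Then both $\omega_i$ would tend to infinity as $w\to0$, contradicting \eqref{eq:sub}.
\end{remark}

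\subsection{Tensor squares}
Suppose that $\mu_1=\mu_2$, with measure $\sigma$. By Lemma~\ref{lem:density}, the hypotheses of Theorem~\ref{thm:main} say that $\sigma$ is not concentrated at $0$ and $\int x^{-2}d\sigma>1$. Then
\[
\cot\frac\phi2=4y,\qquad\text{where}\quad\int\frac{\sigma(dx)}{x^2+y^2}=1 .
\]

\begin{prop}[Exterior algebra of the Lie algebra]
Let $W=\bigwedge\mathfrak g$, where $\mathfrak g$ is the complexified Lie algebra of $G$. Then $\cX(\nu)$ converges to the hard-wall sine process with $\phi=\arccos\frac13$.
\end{prop}

\begin{proof}
By Kostant's theorem~\cite{Kos}, $\bigwedge\mathfrak g$ is the sum of $2^n$ copies of $V_\rho\otimes V_\rho$. The limit shape of $\rho$ is uniform on $[-1,1]$, so $F(u)=\frac12(u+\sqrt{u^2-1})$. The equation $H(\ii y)=\ii y$ gives $y=1/\sqrt8$. Hence $\cot(\phi/2)=\sqrt2$.
\end{proof}

\begin{prop}[Rectangles of partial height]
Let $\lambda=(k^l,0^{n-l})$, where $k/n\to\kappa>0$ and $l/n\to\alpha\in(0,1)$. Put
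\[
p=\frac{1-\alpha}2,\qquad q=\frac{1-\alpha+\kappa}2,\qquad t=\frac{1+\kappa}2,\qquad \Upsilon=pq+qt-pt-4pqt .
\]
If $\Upsilon>0$, then for $W=V_\lambda\otimes V_\lambda$ the configuration $\cX(\nu)$ converges to the hard-wall sine process with $\cot(\phi/2)=4\sqrt\Upsilon$.
\end{prop}

\begin{proof}
The limit shape has density $1$ on $[-t,-q]\cup[-p,p]\cup[q,t]$. Therefore
\[
F(u)=\frac{u\,(u^2+pt-pq-qt)}{u^2-2pqt}.
\]
So $\sigma$ is carried by $\pm\sqrt{2pqt}$ and has mass $\Upsilon+2pqt$. Thus $y^2=\Upsilon$.
\end{proof}

At $\alpha=1$ the formula for the density stays valid, but universality fails.

\begin{prop}[The exceptional case]\label{prop:exception}
Let $G=\Sp_{2n}$ and $W=V_{(k^n)}\otimes V_{(k^n)}$, with $k/n\to\kappa>0$. The density of the limit shape at the wall lies in $(0,1)$. However, no limit point of $\cX(\nu)$ is a hard-wall sine process.
\end{prop}

\begin{proof}
Here $H_i(u)=-c/u$ with $c=\kappa(1+\kappa)/4$. As $w=\ii s\to0$, the solution of \eqref{eq:sub} tends to $(\ii\sqrt c,\ii\sqrt c)$. So the density at the wall is $\phi/\pi$ with $\cot(\phi/2)=4\sqrt c$.

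By~\cite{Oka}, $W$ is the multiplicity-free sum of the $V_\nu$ with $\nu\subset((2k)^n)$ and all rows even. Thus the leftmost particle $\nu_n+1$ always sits at an odd site. In a hard-wall sine process, site $1$ is empty and site $2$ is occupied with probability
\[
\bigl(1-\KK_\phi(1,1)\bigr)\KK_\phi(2,2)+\KK_\phi(1,2)^2>0.\qedhere
\]
\end{proof}

In this example $H_1'(\ii y_1)H_2'(\ii y_2)=1$. So the linear system in Step~2 of Proposition~\ref{prop:ETH} is singular.

\section*{Conclusion and future work}

The discrete hard-wall sine kernel, found in exactly solvable models, governs general tensor products for the symplectic and orthogonal groups. Its parameter is determined by the limit shapes of the factors alone. Among nontrivial shapes that give a density in $(0,1)$ at the wall, the only exception is a pair of equal rectangles of full height.

The following questions are not settled here.
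\begin{itemize}
\item We do not treat density $0$ or $1$ at the wall. At the threshold $\int x^{-2}d\sigma_1\int x^{-2}d\sigma_2=1$ we expect the symmetric Pearcey kernel of~\cite{BK}, under additional regularity assumptions.
\item When both factors are close to the same rectangle, there should be a crossover between the limit in Proposition~\ref{prop:exception} and the hard-wall sine process. We do not know its scale or its correlation functions.
\item The measure \eqref{eq:measure} uses the trace on $W$. The specializations proposed in~\cite{NNS} replace dimensions by character values. The resulting state is no longer tracial, and the Schwinger--Dyson equations would have to be modified.
\end{itemize}

\appendix
\section{The density at the wall}\label{app:density}

\begin{proof}[Proof of Lemma~\ref{lem:density}]
Put
\[
k_i(y)=\int\frac{\sigma_i(dx)}{x^2+y^2},\qquad a_i(y)=y^2k_i(y),\qquad\text{so that}\quad H_i(\ii y)=\ii y\,k_i(y).
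\]
By symmetry and uniqueness, the solution of \eqref{eq:sub} at $w=\ii s$, $s>0$, has the form $(\ii y_1(s),\ii y_2(s))$. Moreover,
\begin{equation}\label{eq:cot}
y_1(s)+y_2(s)-s=\frac12\cot\frac{\ii\,\mathcal C_\mu(\ii s)}2 .
\end{equation}

\medskip\noindent\emph{Step 1: (a) implies (b).}
By \eqref{eq:cot}, $y_1(s)+y_2(s)$ has a finite positive limit. Take a limit point $(y_1,y_2)$, say with $y_2>0$. Then $y_1=y_2k_2(y_2)>0$, because $\sigma_2\ne0$. So we can pass to the limit in \eqref{eq:sub}.

\medskip\noindent\emph{Step 2: Consequences of (b).}
The system in (b) is equivalent to
\begin{equation}\label{eq:ak}
a_1(y_1)=a_2(y_2),\qquad k_1(y_1)k_2(y_2)=1 .
\end{equation}
We have
\[
|H_i'(\ii y)|=\left|\int\frac{x^2-y^2}{(x^2+y^2)^2}\,\sigma_i(dx)\right|\le k_i(y),
\]
with equality only if $\sigma_i$ is concentrated at $0$. Nondegeneracy now gives the inequality in \eqref{eq:stable}.

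The self-map $H_2\circ H_1$ of $\CC_+$ is therefore not the identity. By the Schwarz lemma it has at most one fixed point, which proves uniqueness at $w=0$. The implicit function theorem shows that $y_i(s)\to y_i$ as $s\downarrow0$. With \eqref{eq:cot}, this gives (a) and the formula for $\phi$. For $s\ge s_0>0$ we have $s_0\le y_i(s)\le s+\sigma_j(\RR)/s_0$, and the compactness statement follows.

\medskip\noindent\emph{Step 3: Equivalence of (b) and (c).}
The function $k_i$ decreases strictly from $\int x^{-2}d\sigma_i$ to $0$. The function $a_i$ increases from $\sigma_i(\{0\})$ to $\sigma_i(\RR)$, strictly unless $\mu_i$ is rectangular. So \eqref{eq:ak} implies (c).

Conversely, assume (c). If one of the shapes, say $\mu_1$, is rectangular, then $a_1$ is constant. The first equation in \eqref{eq:ak} then determines $y_2$, and the second determines $y_1$.

Otherwise, let the common value $a_1(y_1)=a_2(y_2)$ run over the nonempty interval
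\[
\bigl(\max_i\sigma_i(\{0\}),\ \min_i\sigma_i(\RR)\bigr).
\]
The product $k_1(y_1)k_2(y_2)$ varies continuously and tends to $0$ at the right end. At the left end it tends to $\infty$ if some $\sigma_i$ has an atom at $0$, and to $\int x^{-2}d\sigma_1\int x^{-2}d\sigma_2>1$ otherwise. Hence it takes the value $1$.
\end{proof}

\end{document}
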